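# Arbitrary torsion in the homology of ordered configuration spaces of planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that ordered configuration spaces of graphs have torsion-free homology: $H_3(\mathrm{Conf}_5(K_{5,10});\mathbb Z)$ contains $\mathbb Z/3$. More generally, after suspension, every finite complex is a homotopy retract of the ordered and of the unordered configuration space of a planar graph. This also disproves conjectures of An–Knudsen on planar graph braid groups and of Bayer–Jelić Milutinović–Vega on planar matching complexes.

## 1. Introduction

Graphs are finite and simple. Let $\mathrm{Conf}_n(G)$ be the space of $n$-tuples of distinct points of a graph $G$, and let $\mathrm{UConf}_n(G)=\mathrm{Conf}_n(G)/S_n$. Homology is integral unless stated otherwise.

**Conjecture** (Chettih–Lütgehetmann [CL, Conjecture 1.3]; also [HKW, Conjecture 1.7]). *For every graph $G$ and every $n$, the homology of $\mathrm{Conf}_n(G)$ is torsion-free.*

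The faces of the *independence complex* $\mathrm{Ind}(L)$ of a graph $L$ are its independent vertex sets. The faces of the *matching complex* $M(B)$ of a graph $B$ are its sets of pairwise disjoint edges, so $M(B)$ is the independence complex of the line graph of $B$. We write $X\preceq Y$ if $X$ is a homotopy retract of $Y$. This relation is transitive and is preserved by the suspension $\Sigma$.

### Previous results

- **Ordered configurations.** The conjecture holds for trees with loops [CL] and for $n=2$ [KP]. An [An] reported in October 2026 that no torsion was known.

- **Unordered configurations.** Ko and Park [KP] found 2-torsion in $H_1$ for non-planar graphs. An [An] then obtained torsion of every finite order, using non-planar complete bipartite graphs. His $p$-torsion uses at least $p$ particles, and he observed that the conjecture would make this necessary.

- **Planar graphs.** An and Knudsen [AK] proved that, for planar $G$, the groups $H_2(\mathrm{UConf}_n(G))$ are generated under edge stabilization by classes from disjoint unions of cycle, star and theta graphs. They conjectured the same in all degrees [AK, Conjecture 1.2].

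- **Matching complexes.** Torsion occurs for complete and complete bipartite graphs [SW]. Bayer, Jelić Milutinović and Vega [BJV] proved that the matching complex of an outerplanar graph is contractible or homotopy equivalent to a wedge of spheres. They conjectured the same for all planar graphs. Skwarski showed that *independence* complexes of planar graphs realize all finite complexes up to suspension (see [Ba, Theorem 7.3]), but his graphs need not be line graphs.

### New results

**Theorem A.** *The group $H_3(\mathrm{Conf}_5(K_{5,10}))$ has a direct summand $\mathbb Z/3$. In particular, the conjecture is false.*

**Theorem B.** *Let $K$ be a finite simplicial complex with $N\ge1$ simplices. There are a connected planar graph $G$ of maximum degree at most $6$ and integers $d\geq 1$ and $n=O(N^4)$ such that*
$$\Sigma^dK\preceq\Sigma\,\mathrm{Conf}_n(G)\qquad\text{and}\qquad \Sigma^dK\preceq\Sigma\,\mathrm{UConf}_n(G).$$

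The suspensions on the right cannot be removed, since configuration spaces of graphs are aspherical.

**Theorem C.** *For every nonempty finite simplicial complex $K$ there are a planar bipartite graph $B$ of maximum degree at most $3$ and an integer $d$ such that $\Sigma^dK\preceq M(B)$.*

Taking $K=\mathbb{RP}^2$ disproves the conjecture of [BJV].

**Corollary D.**

1. *Every finitely generated abelian group is a direct summand of both $H_q(\mathrm{Conf}_n(G))$ and $H_q(\mathrm{UConf}_n(G))$ for some $q$, $n$ and connected planar $G$.*
2. *For $\mathbb Z/m$, $m\ge2$, one can take $n=O((\log m)^4)$. Thus $p$-torsion does not require $p$ particles.*
3. *The An–Knudsen conjecture is false. It remains false if cycle, star and theta graphs are replaced by all graphs with at most $k$ vertices of degree at least $3$, for any fixed $k$.*

### Method

The decomposition in §3 resembles Wiltshire-Gordon's description of configurations in a product [WG]. Each non-collision condition in $X\times Y$ can be enforced in either factor. So $\mathrm{Conf}_n(X\times Y)$ is a union of products, indexed by the ways of distributing the conditions between the factors. It therefore depends only on the *diagram* of partially constrained spaces of each factor, and these diagrams can be simplified or split separately.

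We consider a network cut into two pieces. The condition that a shared junction is not used from both sides can be enforced in either piece. A retraction between the diagrams of two small pieces then gives a retraction in every network containing them (§3). Three such retractions (§4) prove Theorem C. The decisive one simulates a three-element edge by an ordinary planar graph. Section 2 transfers the result to configuration spaces.

## 2. From matching complexes to configuration spaces

Let $B$ be a bipartite graph without isolated vertices, with parts $I=\{1,\dots,n\}$ and $W$, where $n\geq1$. Its *double* $D(B)$ has vertex set $W\sqcup\{a_i,b_i:i\in I\}$. It has two edges $a_ih$ and $b_ih$ for every edge $ih$ of $B$.

**Proposition 2.1.** *Let $G$ contain $D(B)$ as a subgraph, and suppose that every edge of $G$ incident to some $b_i$ lies in $D(B)$. Then $\Sigma^2M(B)$ is a homotopy retract of both $\Sigma\,\mathrm{Conf}_n(G)$ and $\Sigma\,\mathrm{UConf}_n(G)$.*

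The complex $Y$ in the proof was suggested by the configuration spaces with sinks of [CL]. Step 2 is the usual argument for splitting suspended polyhedral products (compare [BBCG]).

*Proof.* Give each edge length $1$. For an edge $ih$ of $B$, let $\gamma_{ih}\colon[0,2]\to G$ be the unit-speed path from $b_i$ through $h$ to $a_i$. Let $\Theta_i$ be the union of these paths for fixed $i$. Regard it as a CW complex with two vertices $a_i,b_i$ and with 1-cells $\gamma_{ih}$.

Let $Y\subset\prod_i\Theta_i$ be the subcomplex of product cells whose one-dimensional factors are indexed by a matching of $B$. For $i\ne j$ we have $\Theta_i\cap\Theta_j\subset W$. A point of $Y$ has at most one coordinate equal to any given $h\in W$. Hence
$$Y\subset \mathrm{Conf}_n(G).$$

Let
$$C=\{t\in[0,\infty)^{E(B)}:\ \operatorname{supp}t\text{ is a matching}\}.$$
This is the open cone on $M(B)$, so its one-point compactification $C^+$ is homeomorphic to $\Sigma M(B)$.

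Put $Y_i=\{y\in Y:y_i=a_i\}$ and $Y^\circ=Y\setminus\bigcup_iY_i$. For $y\in Y^\circ$, set $t_{ih}(y)=t$ if $y_i=\gamma_{ih}(t)$ with $t>0$, and set $t_{ih}(y)=0$ otherwise. These coordinates identify $Y^\circ$ with $C\cap[0,2)^{E(B)}$.

For $\ell\in[1,2]$, define $\pi_\ell\colon Y\to C^+$ by
$$\pi_\ell(y)=\Big(\frac{t_e(y)}{\ell-t_e(y)}\Big)_{e\in E(B)}$$
if $y\in Y^\circ$ and all $t_e(y)<\ell$, and by $\pi_\ell(y)=\infty$ otherwise. This is a homotopy from $\pi_1$ to $\pi_2$. The map $\pi_2$ identifies $C^+$ with $Y/\bigcup_iY_i$.

*Step 1: $\pi_1$ factors as $Y\to\mathrm{Conf}_n(G)\to\mathrm{UConf}_n(G)\to C^+$.*

The sets $O_i=\bigcup_h\gamma_{ih}([0,1))$ are pairwise disjoint. They are open in $G$ by the hypothesis on the $b_i$. Let $U\subset\mathrm{UConf}_n(G)$ be the open set of configurations with exactly one point $x_i$ in each $O_i$. For $x\in U$, define $t_{ih}\in[0,1)$ as above and put
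$$\tau_{ih}=\frac{t_{ih}}{1-t_{ih}},\qquad 
\omega_{ih}=\max\Big(0,\ \tau_{ih}-\sum_{j\ne i,\ jh\in E(B)}\tau_{jh}\Big).$$
For each $i$, at most one $\omega_{ih}$ is positive. The same holds for each $h$. Thus $\omega\in C$. Define $c\colon \mathrm{UConf}_n(G)\to C^+$ to be $\omega$ on $U$ and $\infty$ elsewhere.

To prove continuity, take a sequence in $U$ converging to a configuration $x\notin U$. Any subsequence has a further subsequence along which, for each $i$, the point in $O_i$ converges to some $x_i\in\overline{O_i}$. The $x_i$ are the $n$ distinct points of $x$. Since $x\notin U$, some $x_i$ is a vertex $h\in W$, and then $\tau_{ih}\to\infty$. For $j\ne i$ we have $x_j\neq h$, so $\tau_{jh}$ stays bounded. Hence $\omega_{ih}\to\infty$, as required.

A point $y\in Y$ maps into $U$ exactly when $y\in Y^\circ$ and all $t_e(y)<1$. In that case the support of $t(y)$ is a matching, so $\omega=\tau$. The composite is therefore $\pi_1$.

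*Step 2: $\Sigma\pi_2$ has a homotopy section.*

Base $Y$ at $(a_1,\dots,a_n)$. Let $Z_0=Y$ and $Z_k=Y/(Y_1\cup\dots\cup Y_k)$. Replacing the $k$th coordinate by $a_k$ is a retraction $Y\to Y_k$ that preserves every $Y_j$. It induces a retraction of $Z_{k-1}$ onto the image $A_k$ of $Y_k$. The cofibre sequence $A_k\to Z_{k-1}\to Z_k$ therefore splits after one suspension. Composing the sections of the maps $\Sigma Z_{k-1}\to\Sigma Z_k$ proves the claim.

Thus $\Sigma\pi_1$ has a homotopy section. Its target is $\Sigma^2M(B)$, and it factors through both suspended configuration spaces. ∎

**Proof of Theorem A.** Take $B=K_{5,5}$, so that $D(B)=K_{5,10}$. The $5\times5$ chessboard complex $M(K_{5,5})$ has $H_2\cong\mathbb Z/3$ [SW]. By Proposition 2.1, this group is a direct summand of
$$H_4(\Sigma\,\mathrm{Conf}_5(K_{5,10}))\cong H_3(\mathrm{Conf}_5(K_{5,10})).\qquad∎$$

The rest of the paper does not use the calculation from [SW].

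## 3. Diagrams of constraints

Fix a finite set $T$. A *$T$-graph* is a graph $P$ in which each vertex $v$ has a label $\lambda(v)\subseteq T$. The label $\lambda(\sigma)$ of a face $\sigma$ of $\mathrm{Ind}(P)$ is the union of the labels of its vertices. For $A\subseteq T$, let
$$P(A)=\{\sigma\in\mathrm{Ind}(P):\lambda(\sigma)\subseteq A\}.$$

A *$T$-map* $P\to Q$ is a continuous map $\mathrm{Ind}(P)\to\mathrm{Ind}(Q)$ that sends $P(A)$ into $Q(A)$ for every $A$. Write $P\preceq_TQ$ if there are $T$-maps $f\colon P\to Q$ and $g\colon Q\to P$ such that $gf$ is homotopic to the identity through $T$-maps.

Let $SP$ be the disjoint union of $P$ and an edge whose two vertices have empty labels. Then $(SP)(A)=\Sigma(P(A))$.

Given $T$-graphs $H$ and $P$, form the graph $H\odot P$ from their disjoint union by joining $v\in H$ to $v'\in P$ whenever $\lambda(v)\cap\lambda(v')\ne\varnothing$. A face of $\mathrm{Ind}(H)$ and a face of $\mathrm{Ind}(P)$ have independent union exactly when their labels are disjoint. Therefore
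$$\mathrm{Ind}(H\odot P)=\bigcup_{A\subseteq T}H(T\setminus A)*P(A).\tag{1}$$
This resembles the cover in [WG, §1.2], with joins in place of products.

**Lemma 3.1.** *If $S^kP\preceq_TQ$, then $\Sigma^k\mathrm{Ind}(H\odot P)\preceq\mathrm{Ind}(H\odot Q)$ for every $T$-graph $H$.*

*Proof.* Join the two maps and the homotopy with the identity of $\mathrm{Ind}(H)$. They respect each term of (1), so $\mathrm{Ind}(H\odot S^kP)\preceq\mathrm{Ind}(H\odot Q)$. The graph $H\odot S^kP$ is the disjoint union of $H\odot P$ and $k$ edges. Its independence complex is therefore $\Sigma^k\mathrm{Ind}(H\odot P)$. ∎

We use this lemma in two settings.

- **Graphs.** Let $P$ be an induced subgraph of a graph $L$, let $H=L-P$, and let $T$ be the set of neighbours of $P$ in $H$. Label each vertex of $P$ by its neighbours in $T$. Label $t\in T$ by $\{t\}$, and the other vertices of $H$ by $\varnothing$. Then $L=H\odot P$.

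- **Hypergraphs.** Divide the edges of a hypergraph into two families whose common vertices lie in $T$. Let $H$ and $P$ be their intersection graphs, with each edge $e$ labelled by $e\cap T$. Then $H\odot P$ is the intersection graph of the whole hypergraph.

**Lemma 3.2.** *Let $\mathcal D$ be a nonempty family of subsets of $T$, closed under taking subsets. Suppose that $P(A)=P(\varnothing)$ for $A\in\mathcal D$, and that $P(A)$ is contractible for $A\notin\mathcal D$. Suppose also that there are a $T$-map $f\colon P\to Q$ and a continuous map*
$$r\colon\bigcup_{A\in\mathcal D}Q(A)\to P(\varnothing)$$
*such that $rf|_{P(\varnothing)}$ is homotopic to the identity of $P(\varnothing)$. Then $P\preceq_TQ$.*

*Proof.* Extend $r$ over the remaining faces $\sigma$ of $\mathrm{Ind}(Q)$ by induction on dimension, sending $\sigma$ into $P(\lambda(\sigma))$. This is possible because that complex is contractible and already contains the image of $\partial\sigma$. The result is a $T$-map $g$.

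Every face $\sigma$ of $\mathrm{Ind}(P)$ outside $P(\varnothing)$ has $\lambda(\sigma)\notin\mathcal D$. So the same induction extends the given homotopy to a homotopy from $gf$ to the identity that sends $\sigma\times[0,1]$ into $P(\lambda(\sigma))$. ∎

For $T\neq\varnothing$, let $E_T$ be a single vertex labelled $T$, and put $\partial Q=\bigcup_{A\ne T}Q(A)$.

**Lemma 3.3.** *Let $k\ge1$. Suppose that $Q(\varnothing)$ contains a $(k-1)$-sphere $\mu$ that is null-homotopic in $\mathrm{Ind}(Q)$. Suppose that the inclusion $\mu\subset\partial Q$ has a left homotopy inverse. Then $S^kE_T\preceq_TQ$.*

*Proof.* The complex $(S^kE_T)(T)$ is a $k$-disc, and $(S^kE_T)(A)$ is its boundary for every $A\ne T$. Identify this boundary with $\mu$ and extend over the disc by the null-homotopy. Apply Lemma 3.2 with $\mathcal D$ the family of proper subsets of $T$. ∎

## 4. Three local replacements

Labels that are not specified are empty.

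### 4.1. Splitting a vertex

The first replacement is a diagram version of known suspension moves of Csorba [Cs] and Barmak [Ba].

**Lemma 4.1.** *Let $T=T_1\sqcup T_2$ be nonempty. Let $Q$ be the path $x_1x_2x_3x_4$, with $\lambda(x_1)=T_1$ and $\lambda(x_4)=T_2$. Then $SE_T\preceq_TQ$.*

*Proof.* The complex $\mathrm{Ind}(Q)$ is the path $(x_3,x_1,x_4,x_2)$, so it is contractible. Its middle edge has label $T$. Hence $\partial Q$ lies in the disjoint union of the other two edges, and retracts onto $\mu=\{x_2,x_3\}\subset Q(\varnothing)$. Apply Lemma 3.3. ∎

This includes the operation of subdividing an edge by three new vertices. For independence complexes, take $T_2$ to be a single neighbour of the vertex being replaced. For matching complexes, take $T_1$ and $T_2$ to be the two endpoints of the edge.

### 4.2. Removing a crossing

The second replacement serves the same purpose as Skwarski's construction. Related ladder replacements appear in [Ok].

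Let $T=\{1,2,3,4\}$. Let $P_\times$ consist of two non-adjacent vertices $x,y$ with labels $\{1,3\}$ and $\{2,4\}$. Let $Q_\times$ consist of the hexagon
$$p_1,\ q,\ p_2,\ q_3,\ p,\ q_4\qquad\text{(in cyclic order)},$$
the chord $pq$, and a further vertex $z$ adjacent only to $q$. Set
$$\lambda(p_i)=\{i\},\qquad\lambda(q_j)=\{j\},\qquad\lambda(z)=\{1,2\}.$$

**Lemma 4.2.** $SP_\times\preceq_TQ_\times$.

*Proof.* Let $\mathcal D$ consist of the subsets of $T$ containing neither $\{1,3\}$ nor $\{2,4\}$. Call the two new vertices of $SP_\times$ also $p$ and $q$. The complex $(SP_\times)(A)$ is as follows:

- for $A\in\mathcal D$, it is the two-point set $\{p,q\}$;
- for any other proper subset $A$, it is one of the paths $(p,x,q)$ and $(p,y,q)$;
- for $A=T$, it is a disc bounded by these two paths.

The complex $\mathrm{Ind}(Q_\times)$ is the union of the simplex $\{q,q_3,q_4\}$ and the complex $\mathrm{Ind}(Q_\times-q)$, which is a cone with apex $z$. These meet in the edge $\{q_3,q_4\}$. Hence $\mathrm{Ind}(Q_\times)$ is contractible.

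Map $(p,x,q)$ onto the path $(p,p_1,q_3,q)$ in $Q_\times(\{1,3\})$. Map $(p,y,q)$ onto the path $(p,p_2,q_4,q)$ in $Q_\times(\{2,4\})$. Extending over the disc gives a $T$-map $f$.

The only edges of $\mathrm{Ind}(Q_\times)$ between $\{p,p_1,p_2,z\}$ and $\{q,q_3,q_4\}$ are
$$p_1q_3,\qquad p_2q_4,\qquad zq_3,\qquad zq_4.$$
None of their labels lies in $\mathcal D$. Sending the first vertex set to $p$ and the second to $q$ therefore defines the map $r$ required by Lemma 3.2. ∎

### 4.3. Simulating a three-element edge

Let $T=\{u,v,w\}$. Let $\Pi$ be the graph on $\{0,1,2,3,4\}\sqcup T$ with edges
$$01,\ 12,\ 23,\ 34,\ 40,\qquad u0,\ u1,\ v2,\ w3,\ w4.$$
It is a pentagon with two triangles and one pendant edge attached. It can be drawn in a disc with $u,v,w$ on the boundary. Let $Q_\Pi$ be its line graph, with $\lambda(e)=e\cap T$. Then $\mathrm{Ind}(Q_\Pi)=M(\Pi)$, and $\partial Q_\Pi$ consists of the matchings that do not cover all of $u,v,w$.

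**Lemma 4.3.** $S^2E_T\preceq_TQ_\Pi$.

*Proof.* The complex $Q_\Pi(\varnothing)$ is the circle
$$\mu=(01,\ 23,\ 40,\ 12,\ 34,\ 01).$$
We check the two conditions of Lemma 3.3.

*The circle is null-homotopic in $M(\Pi)$.* The path $\alpha=(01,w4,u1,40)$ lies in the link of the vertex $23$. It is therefore homotopic, relative to its endpoints, to $(01,23,40)$. Likewise $\beta=(40,w3,u0,34)$ lies in the link of $12$ and is homotopic to $(40,12,34)$. So $\mu$ is homotopic to the loop $\alpha\cdot\beta\cdot(34,01)$. This loop lies in the link of $v2$, and hence is null-homotopic.

*The inclusion $\mu\subset\partial Q_\Pi$ has a left homotopy inverse.* The edges of $\Pi$ disjoint from $01$ are $v2,23,34,w3,w4$. So the maximal faces of $M(\Pi)$ containing the vertex $01$ are
$$\{01,v2,w4\},\quad\{01,v2,w3\},\quad\{01,v2,34\},\quad\{01,23,w4\}.$$
All four lie in $\partial Q_\Pi$. Perform the following elementary collapses in $\partial Q_\Pi$.

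1. Collapse $\{01,v2,w4\}$ through $\{v2,w4\}$. This face is free: its only other extensions in $M(\Pi)$ use $u0$ or $u1$, and they cover all of $T$.
2. Collapse $\{01,v2,w3\}$ through $\{01,w3\}$, which is free by the list above.
3. Collapse $\{01,v2,34\}$ through $\{01,v2\}$, which is now free.

The resulting deformation retract of $\partial Q_\Pi$ contains $\mu$, and the edge $\{01,34\}$ of $\mu$ lies in none of its triangles. Identify the complement of this open edge to a point. This gives a map to a circle whose restriction to $\mu$ is a homotopy equivalence, as required. ∎

## 5. Universality

**Proof of Theorem C.** Let $L_0$ have the $N$ simplices of $K$ as vertices, two being adjacent when neither contains the other. Then $\mathrm{Ind}(L_0)$ is the barycentric subdivision of $K$.

We make a sequence of replacements from §4. At each one, Lemma 3.1 shows that an iterated suspension of the old complex is a homotopy retract of the new one.

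*Step 1: remove crossings.* Draw $L_0$ with straight edges in general position. There are $O(N^2)$ edges and $O(N^4)$ crossings. Choose disjoint small discs around the crossings.

At each crossing, subdivide one strand by three vertices $t_1,x,t_3$ and the other by $t_2,y,t_4$ (Lemma 4.1). Place $t_1,t_2,t_3,t_4$ in cyclic order on the boundary of the disc. The vertices $x,y$ form a copy of $P_\times$. Replace it by $Q_\times$ (Lemma 4.2).

The replacement can be drawn in the disc without crossings. Draw the hexagon with the chord $pq$ inside it, and draw the spokes $p_1t_1$, $p_2t_2$, $q_3t_3$, $q_4t_4$. The region between the first two spokes has $q,t_1,t_2$ on its boundary. Put $z$ there and join it to these three vertices. We obtain a planar graph $L_1$.

*Step 2: reduce degrees.* If a vertex has degree $k\ge4$, apply Lemma 4.1 with $T_1$ a pair of its neighbours that are consecutive in the planar embedding. This preserves planarity. It replaces the vertex by four vertices of degrees $3,2,2,k-1$ and changes no other degree.

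Repeat until all degrees are at most $3$, and then subdivide every edge by three vertices. We obtain a planar graph $L_2$ of maximum degree at most $3$ in which no two vertices of degree $3$ are adjacent.

*Step 3: pass to a matching complex.* Form a hypergraph whose vertices are the midpoints of the edges of $L_2$. For each vertex $x$ of $L_2$, take one hyperedge consisting of the midpoints of the edges at $x$. Enlarge any hyperedge of size less than $2$ to size $2$ by adding new vertices that belong to no other hyperedge. The intersection graph of this hypergraph is $L_2$.

Replace the three-element hyperedges, one at a time, by copies of $\Pi$ (Lemma 4.3). The result is a simple graph $\Gamma$ without isolated vertices. An iterated suspension of $\mathrm{Ind}(L_2)$ is a homotopy retract of $M(\Gamma)$.

To see that $\Gamma$ is planar, surround each vertex of $L_2$ by a disc with the adjacent midpoints on its boundary. Choose these discs to meet only at midpoints. Each edge, or copy of $\Pi$, can be drawn in the corresponding disc.

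The pentagon vertices have degree $3$. Each midpoint lay in two hyperedges, at most one of which had size $3$, so its degree in $\Gamma$ is at most $2+1$. Thus $\Gamma$ has maximum degree at most $3$.

*Step 4: make the graph bipartite.* Let $B$ be obtained by subdividing every edge of $\Gamma$ by three vertices (Lemma 4.1). Let $I$ consist of the first and third new vertices on each edge, and let $W$ consist of all other vertices. Then $B$ is planar, has maximum degree at most $3$, and is bipartite with parts $I,W$. By transitivity, $\Sigma^dK\preceq M(B)$ for some $d$. ∎

**Proof of Theorem B.** Use the graph $B$ just constructed. Step 1 produces $O(N^4)$ vertices and edges, and each later step increases the size by at most a constant factor. Hence $n=|I|=O(N^4)$.

Every vertex of $I$ has degree $2$. So $D(B)$ is obtained from $B$ by replacing certain paths of length two by two parallel copies. It is therefore planar, of maximum degree at most $6$.

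If $D(B)$ is disconnected, choose a vertex $a_i$ in each component and join the chosen vertices by a path. This preserves planarity and the degree bound, and adds no edge at any $b_i$. Call the resulting connected graph $G$. By Proposition 2.1,
$$\Sigma^{d+2}K\preceq\Sigma^2M(B)\preceq\Sigma\,\mathrm{Conf}_n(G),$$
and likewise for $\mathrm{UConf}_n(G)$. ∎

## 6. Proof of Corollary D

**(1)** Every finitely generated abelian group is $H_1(K)$ for some finite simplicial complex $K$. Apply Theorem B.

**(2)** Write $m=\sum_{i=0}^{\ell}\varepsilon_i2^i$ in binary. The presentation complex of
$$\big\langle x_0,\dots,x_\ell\ \big|\ x_i^2x_{i+1}^{-1}\ (0\le i<\ell),\ \ x_0^{\varepsilon_0}\cdots x_\ell^{\varepsilon_\ell}\big\rangle$$
has first homology $\mathbb Z/m$. Its relators have total length $O(\log m)$, so it has a triangulation with $O(\log m)$ simplices. Apply Theorem B.

**(3)** Fix $k\ge2$, and choose an odd prime $p$ with $2p-2>k$. Let $F$ be a graph each of whose components has at most $k$ vertices of degree at least $3$.

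The unordered configuration spaces of each component are homotopy equivalent to complexes of dimension at most $k$ [Św]. The Steenrod power $\mathcal P^1$ raises degree by $2p-2$, so it vanishes on their mod $p$ cohomology. Each $\mathrm{UConf}_j(F)$ is a disjoint union of products of such spaces. By the Künneth and Cartan formulas, $\mathcal P^1$ vanishes on $H^*(\mathrm{UConf}_j(F);\mathbb F_p)$.

Now apply Theorem B to a triangulation of $\mathbb{CP}^p$. If $x$ generates $H^2(\mathbb{CP}^p;\mathbb F_p)$, then $\mathcal P^1x=x^p$ pairs nontrivially with the integral fundamental class. Steenrod powers are natural and commute with suspension. Hence, for the resulting planar graph $G$, there are classes
$$\xi\in H^*(\mathrm{UConf}_n(G);\mathbb F_p),\qquad \zeta\in H_*(\mathrm{UConf}_n(G);\mathbb Z)$$
with $\langle\mathcal P^1\xi,\zeta\rangle\ne0$.

By naturality, $\langle\mathcal P^1\xi,-\rangle$ vanishes on the image in homology of every continuous map $\mathrm{UConf}_j(F)\to\mathrm{UConf}_n(G)$, for all $j$ and all $F$ as above. So $\zeta$ is not in the subgroup generated by these images. Embeddings and edge stabilizations act on homology through continuous maps [AK, §2], so this proves the assertion. The case $k=2$ includes all disjoint unions of cycle, star and theta graphs. ∎
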